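\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\Br}{Br}
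\DeclareMathOperator{\Prob}{Prob}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Soluble fibres in conic bundles of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conic bundle over $\Q$ with one smooth soluble fibre is expected to have infinitely many. We prove unconditionally that, for every separable polynomial $P$, the surface $y^2-az^2=P(t)$ has Zariski dense rational points for all $a$ in a subgroup of finite index of $\Q^\times/\Q^{\times2}$, and hence for a positive proportion of $a$. We obtain the same conclusion for a positive proportion of the members of certain families of diagonal conic bundles of arbitrary degree. We also prove the Loughran--Smeets conjecture for two classes of conic bundles in which the dimension is fixed and the irreducible factors of the discriminant have unbounded degree.
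\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Fibres with no obstructing prime}
A smooth conic over $\Q$ has a rational point precisely when it has a $p$-adic point for every prime $p$. For a family $f:V\to\PP^n_\Q$, Sofos \cite{So18} studied the primes at which a given fibre has no $p$-adic point, and showed that for a typical fibre they are modelled by Brownian motion. The rational points of $V$ lie in the atypical fibres that have no such prime. These fibres are our subject.

Let $f$ be a conic bundle, and let $N(f,B)$ count the $x\in\PP^n(\Q)$ of height $H(x)\leq B$ whose fibre is smooth and has a rational point. Serre \cite{Se90} proved that
\begin{equation}\label{serre}
N(f,B)\ll \frac{B^{n+1}}{(\log B)^{\Delta(f)}},
\end{equation}
where $2\Delta(f)$ is the number of irreducible divisors of $\PP^n_\Q$ along which the Brauer class of the generic fibre has non-trivial residue. Suppose that at least one smooth fibre has a rational point.

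\begin{question}\label{q1}
Are the rational points of $V$ Zariski dense?
\end{question}
\begin{question}\label{q2}
Does \eqref{serre} give the true order of magnitude of $N(f,B)$?
\end{question}

For $n=1$, Schinzel's hypothesis implies a positive answer to Question~\ref{q1}, see \cite{CS,CSD}. Unconditional answers are known when there are at most seven singular geometric fibres \cite{KM}, when the singular fibres lie over rational points \cite{BMS}, and in cases with one further quadratic point \cite{AW}. See \cite{CGM} for eight singular fibres.

Question~\ref{q2} is due to Serre, and Loughran and Smeets \cite{LS} conjectured a positive answer for general fibrations. The known cases include diagonal plane conics \cite{Ho,Guo,LRS}, conic bundle surfaces with at most three non-split geometric fibres \cite{So16}, pencils degenerating over rational points \cite{LM}, and families in many variables \cite{DS}. A weak form is known in general \cite{PS}.

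Both questions meet the same obstacle. If the discriminant has degree $d$, its values have size $B^d$, while a sieve controls only the primes up to a fixed power of $B$. The few larger prime factors do not affect the Brownian limit, but any one of them may destroy solubility. For large $d$ their splitting behaviour is unknown. We shall produce soluble fibres without determining it.

\begin{definition}
A conic bundle $f:V\to\PP^n_\Q$ is \emph{abundant} if, for some $C>0$,
\[
\limsup_{B\to\infty}\ N(f,B)\,\frac{(\log B)^C}{B^{n+1}}>0.
\]
\end{definition}

A thin subset of $\PP^n(\Q)$ has $O(B^{n+1/2}\log B)$ points of height at most $B$, see \cite[\S3.4]{SeT}. The soluble fibres of an abundant bundle therefore form a set that is not thin. Each of them is isomorphic to $\PP^1_\Q$, so $V(\Q)$ is Zariski dense.

\subsection{Quadratic twists}
Our first result places no restriction on the degree or the factorisation of the discriminant.

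\begin{theorem}\label{t:twist}
Let $P\in\Z[t]$ be non-constant and separable. There is a subgroup $\cH$ of finite index in $\Q^\times/\Q^{\times2}$ such that the conic bundle
\begin{equation}\label{chatelet}
X^2-aY^2=P(t)Z^2
\end{equation}
is abundant for every $a\in\cH$. Among the positive square-free integers, those in $\cH$ have a density, which is at least the reciprocal of the index. If $P$ is monic and irreducible of even degree $d$, then the index is at most $2^{11d}$.
\end{theorem}

For a general $P$ of large degree, we know of no earlier proof that \eqref{chatelet} has infinitely many soluble fibres for even one non-square $a$. One may also fix $a$ and vary $P$.

\begin{corollary}\label{c:fixed}
For every even $d\geq2$ there is a square-free integer $a>1$ with the following property. Among the monic $P\in\Z[t]$ of degree $d$, ordered by height, those for which \eqref{chatelet} is abundant have upper density at least $2^{-11d-1}$.
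\end{corollary}

\subsection{Specialisation of Brauer classes}
Theorem~\ref{t:twist} is a case of a statement about all Brauer classes with a given ramification locus. It shows that Question~\ref{q1} has a positive answer up to an index that is bounded in terms of the degree and the order of the classes.

\begin{theorem}\label{t:brauer}
Let $F\in\Z[x_0,\ldots,x_n]$, $n\geq 1$, be a square-free form of degree $d\geq1$ with $r$ irreducible factors. Let $U\subset\PP^n_\Q$ be given by $F\neq0$ and put $R=d(9r+2)$. Fix $m\geq2$ and a point $x_v\in U(\Q_v)$ for every place $v$, and let
\[
\fB=\{\alpha\in\Br(U): m\alpha=0,\ \alpha(x_v)=0\text{ for all }v\}.
\]
Then $\fB$ has a subgroup $\fB_0$ of index at most $m^R$ such that, for every finite subgroup $\fA\subset\fB_0$ and every neighbourhood $\cV$ of $(x_v)$ in $\prod_vU(\Q_v)$,
\begin{equation}\label{rich}
\limsup_{B\to\infty}\frac{(\log B)^r}{B^{n+1}}\,
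\#\{x\in U(\Q)\cap\cV:H(x)\leq B,\ \alpha(x)=0\text{ for all }\alpha\in\fA\}>0.
\end{equation}
\end{theorem}

\subsection{Random conic bundles}
Skorobogatov and Sofos \cite{SS} proved that a positive proportion of diagonal conic bundles have a rational point. Frei and Sofos \cite{FS} proved the Hasse principle for $100\%$ of them, and found a number of soluble fibres that is a small power of the height of the coefficients. These arguments average over the coefficients, and give finitely many fibres on each surface. We obtain infinitely many when the factors occur in pairs of equal degree.

\begin{theorem}\label{t:random}
Fix $k,l\geq1$ and positive integers $d_1,\ldots,d_{k+l}$. Order by height the tuples of integer polynomials $(P_i,P_i')_{1\leq i\leq k+l}$ with $\deg P_i=\deg P_i'=d_i$. The tuples for which
\begin{equation}\label{paired}
\prod_{i=1}^{k}P_i(t)P_i'(t)\,X^2+\prod_{i=k+1}^{k+l}P_i(t)P_i'(t)\,Y^2=Z^2
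\end{equation}
is abundant have positive lower density.
\end{theorem}

The proof is deterministic. It finds such a tuple inside every sufficiently large collection of irreducible polynomials with no fixed prime divisor, see Proposition~\ref{p:ramsey}.

\subsection{The Loughran--Smeets conjecture}
We now turn to Question~\ref{q2}. In the earlier cases known to us, the divisors that contribute to $\Delta(f)$ have degree bounded in terms of $n$. The next two results have no such restriction. The first applies already over $\PP^2$, where linear $F$ and $G$ give the lower bound of Hooley \cite{Ho}.

\begin{theorem}\label{t:free}
Let $n\geq2$ and let $F,G\in\Z[x_1,\ldots,x_n]$ be forms of odd degree. Assume that $FG$ is square-free with $r$ irreducible factors. The conic bundle $f$ over $\PP^n$ given by
\[
x_0X^2+F(x_1,\ldots,x_n)Y^2+G(x_1,\ldots,x_n)Z^2=0
\]
has $\Delta(f)=(r+1)/2$, and $N(f,B)\asymp B^{n+1}(\log B)^{-\Delta(f)}$.
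\end{theorem}

In the second result, every component of the discriminant may have large degree.

\begin{theorem}\label{t:double}
Let $F$ and $G$ be non-constant square-free integer forms in $k$ and $l$ variables, with $r_F$ and $r_G$ irreducible factors. Put $n=2k+2l-1$ and let $(x:x':y:y')$ be coordinates on $\PP^n$. The conic bundle $f$ given by
\[
F(x)F(x')X^2+G(y)G(y')Y^2=Z^2
\]
has $\Delta(f)=r_F+r_G$, and $N(f,B)\asymp B^{n+1}(\log B)^{-\Delta(f)}$.
\end{theorem}

\subsection{The method and its limits}
At a point where $F$ takes an almost-prime value, the vanishing of a Brauer class amounts to boundedly many linear conditions on the class. Theorem~\ref{t:brauer} follows from this by the pigeonhole principle and compactness. The use of almost-primes to reach one unspecified member of a family recalls the work of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} on primitive roots.

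For Theorems~\ref{t:random} and~\ref{t:double} we write the probability that a conic is soluble as an average of box norms of Hilbert symbols. These are non-negative, so no cancellation in character sums is needed. Theorem~\ref{t:random} also requires many polynomials to take almost-prime values at once, with a number of prime factors that does not grow with the number of polynomials. Our argument for this is in the spirit of \cite{GGPY,Ma} and of the second moment method in \cite{BFM}. Theorem~\ref{t:free} uses the free variable $x_0$ and the large sieve.

We do not settle either question in general. The subgroup $\cH$ is not identified, so a prescribed value such as $a=-1$ is not covered. Theorems~\ref{t:twist}, \ref{t:brauer} and~\ref{t:random} give lower bounds only along a sequence of $B$, and not with Serre's power of $\log B$. Our proof of Theorem~\ref{t:random} needs the pairing of the factors.

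\begin{notation}
A polynomial is square-free if it has no repeated non-constant factor over $\Q$. Its height is the largest absolute value of a coefficient. We write $\omega(m)$ for the number of distinct primes dividing $m$, and $(a,b)_v$ for the Hilbert symbol. Implied constants may depend on all fixed data, including the polynomials, but not on $B$, which is assumed large. A conic bundle given by an equation is considered over the open set where the coefficients do not vanish. Changing this set alters $N(f,B)$ by $O(B^n)$.
\end{notation}

\section{Brauer classes with a fixed ramification locus}

\subsection{Auxiliary results from sieve theory}
We use the fundamental lemma in a form that is explicit in the dimension.

\begin{lemma}[Lemma 6.8, \cite{FI}]\label{l:beta}
Let $\kappa>0$, $s\geq9\kappa+1$, $z\geq2$, and let $\cP$ be a set of primes less than $z$. There are weights $\lambda_e^\pm\in[-1,1]$, supported on the products $e\leq z^s$ of distinct primes of $\cP$, such that
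\[
\sum_{e\mid m}\lambda_e^-\leq\mathbf 1_{m=1}\leq\sum_{e\mid m}\lambda_e^+
\]
for every product $m$ of distinct primes of $\cP$. Moreover, let $g$ be multiplicative with $0\leq g(p)<1$ and
\begin{equation}\label{dim}
\prod_{p\in\cP,\ p\geq w}(1-g(p))^{-1}\leq K\Big(\frac{\log z}{\log w}\Big)^\kappa\qquad(2\leq w<z).
\end{equation}
Then
\[
\sum_e\lambda^\pm_eg(e)=(1+\theta^\pm)\prod_{p\in\cP}(1-g(p)),\qquad|\theta^\pm|\leq K^{10}\exp(9\kappa-s).
\]
\end{lemma}

For $F\in\Z[x_1,\ldots,x_k]$, let $g_F(p)$ be the proportion of the points of $\F_p^k$ at which $F$ vanishes.

\begin{lemma}\label{l:mertens}
Let $F$ be square-free of degree $d\geq1$, with $r$ irreducible factors. For some constant $c_F$,
\[
\sum_{p<y}g_F(p)=r\log\log y+c_F+o(1)\qquad(y\to\infty).
\]
There is $p_0(F)$ such that $g_F(p)\leq d/p\leq1/2$ for $p>p_0(F)$, and such that \eqref{dim} holds with $\kappa=r$ and $K=1.01$ whenever $0\leq g\leq g_F$ and all primes of $\cP$ exceed $p_0(F)$.
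\end{lemma}

\begin{proof}
Suppose that $F$ is irreducible, and let $k_F$ be the algebraic closure of $\Q$ in the function field of $F=0$. By the Lang--Weil estimate, $pg_F(p)$ differs by $O(p^{-1/2})$ from the number of primes of degree one of $k_F$ above $p$. The prime ideal theorem gives the first claim in this case. It follows in general because common zeros of distinct factors have density $O(p^{-2})$. The bound $g_F(p)\leq d/p$ holds whenever $F\not\equiv0\bmod p$. Taking logarithms in \eqref{dim} gives the last claim.
\end{proof}

Fix a box $\cB\subset[-1,1]^k$ of positive volume, a modulus $M$ and a vector $c\in\Z^k$. Put
\[
\cA=\{x\in\Z^k\cap B\cB:x\equiv c\bmod M\},\qquad\cX=\operatorname{vol}(\cB)(B/M)^k.
\]
Let $e\leq B$ be coprime to $M$. Each residue class modulo $e$ contains $\cX e^{-k}+O((B/e)^{k-1})$ elements of $\cA$. Hence a union of classes modulo $e$ of density $\gamma$ contains
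\begin{equation}\label{level}
\gamma\big(\cX+O(eB^{k-1})\big)
\end{equation}
elements of $\cA$.

\begin{lemma}\label{l:rough}
Let $F$ be a square-free form in $k$ variables, of degree $d\geq 1$ and with $r$ irreducible factors. Put $\delta=1/(9r+2)$ and $z=B^\delta$, and assume that every prime up to $p_0(F)$ divides $M$. Let $\ell\leq B^{\delta/2}$ be square-free and coprime to $M$, and let $\cP$ be the set of primes $p<z$ with $p\nmid\ell M$. Suppose that we are given
\begin{itemize}
\item for $p\mid\ell$, a set $\Lambda_p\subset\F_p^k$ of density $h(p)$;
\item for $p\in\cP$, a set $\Omega_p\subset\F_p^k$ of zeros of $F$, of density $g(p)$.
\end{itemize}
Let $\cA'$ be the set of $x\in\cA$ that reduce into every $\Lambda_p$ and into no $\Omega_p$. Then
\[
\#\cA'\geq\tfrac12h(\ell)\cX\prod_{p\in\cP}(1-g(p)),\qquad\text{where }h(\ell)=\prod_{p\mid\ell}h(p),
\]
for all $B$ beyond a bound that is independent of $\ell$ and of the sets.
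\end{lemma}

\begin{proof}
Use the weights $\lambda^-$ with $\kappa=r$ and $s=9r+1$, so that $z^s=B^{1-\delta}$. We have $1.01^{10}\exp(-1)<0.41$. By \eqref{level}, the main term is therefore at least $0.59\,h(\ell)\cX\prod_p(1-g(p))$, which is $\gg h(\ell)B^k(\log B)^{-r}$. The error term is
\[
\ll h(\ell)\,\ell B^{k-1}\sum_{e\leq z^s}d^{\omega(e)}\ll h(\ell)B^{k-\delta/4}.\qedhere
\]
\end{proof}

Since $F(x)\ll B^d$ on $\cA$, we have for large $B$ that
\begin{equation}\label{fewprimes}
\text{a non-zero value $F(x)$, $x\in\cA$, has at most $R=d(9r+2)$ prime factors $p\geq z$.}
\end{equation}

\subsection{Proof of Theorem~\ref{t:brauer}}
For the standard facts about Brauer groups used here, see \cite{CTS}. Fix a finite subgroup $\fA\subset\fB$ and a neighbourhood $\cV$ of $(x_v)$. Choose a finite set of places $S$ with the following properties:
\begin{itemize}
\item $S$ contains $\infty$ and all primes up to $p_0(F)$;
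\item $\cV$ contains a product neighbourhood that imposes conditions only at $S$;
\item every $\alpha\in\fA$ extends to the open subscheme $F\neq0$ of $\PP^n_{\Z_S}$.
\end{itemize}
Evaluation of a Brauer class is locally constant on $U(\Q_v)$. Represent each $x_p$ by a primitive vector over $\Z_p$. We can then choose $\cB$, a modulus $M$ whose prime factors are the primes of $S$, and $c$ with $\gcd(c,M)=1$, so that the following holds. Every $x\in\cA$ defines a point of $U(\Q)\cap\cV$, and $\alpha(x)$ is trivial at all places of $S$ for all $\alpha\in\fA$.

Apply Lemma~\ref{l:rough} with $\ell=1$ and with $\Omega_p$ the whole zero set of $F$. It gives $\gg B^{n+1}(\log B)^{-r}$ vectors $x\in\cA$ for which $F(x)$ has no prime factor $p<z$ outside $S$. If such a vector is not primitive, then it is divisible by a prime $p\geq z$. This occurs for $O(B^{n+1}/z)$ vectors, which we discard.

Let $x$ be one of the remaining vectors. If $p\notin S$ and $p\nmid F(x)$, then the image of $\alpha(x)$ in $\Br(\Q_p)$ comes from $\Br(\Z_p)=0$. By \eqref{fewprimes}, at most $R$ places are left. The local invariants at these places define a homomorphism
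\[
\varphi_x:\fA\to(\Z/m\Z)^R.
\]
By the Albert--Brauer--Hasse--Noether theorem, $\alpha(x)=0$ for all $\alpha\in\ker\varphi_x$.

Let $\Phi(\fA,\cV)$ be the set of homomorphisms $\varphi:\fA\to(\Z/m\Z)^R$ such that \eqref{rich} holds with $\ker\varphi$ in place of $\fA$. There are finitely many homomorphisms. One of them thus equals $\varphi_x$ for a fixed positive proportion of our vectors, for a sequence of $B$ tending to infinity. Hence $\Phi(\fA,\cV)$ is non-empty.

If $\fA\subset\fA'$ and $\cV'\subset\cV$, then restriction maps $\Phi(\fA',\cV')$ into $\Phi(\fA,\cV)$. A directed inverse limit of non-empty finite sets is non-empty. As $\fB$ is the union of its finite subgroups, an element of the limit is a homomorphism $\fB\to(\Z/m\Z)^R$. Its kernel is the required subgroup $\fB_0$. \qed

\subsection{Proof of Theorem~\ref{t:twist} and Corollary~\ref{c:fixed}}
Let $d$ be the even member of $\{\deg P,1+\deg P\}$, and put $F(t_0,t_1)=t_1^dP(t_0/t_1)$. This form is square-free. The equation $y^2=F$ defines an \'etale double cover of $U$. The cup product of its class with $a$ is a class $\alpha_a\in\Br(U)$ of order dividing $2$, and $a\mapsto\alpha_a$ is a homomorphism. The fibre of \eqref{chatelet} at $t\in U(\Q)$ is soluble exactly when $\alpha_a(t)=0$.

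Let $S_P$ be the set of places $v$ at which $F$ does not represent a non-zero square of $\Q_v$. The curve $y^2=P(t)$ is geometrically irreducible, so $S_P$ is finite by the Weil bound and Hensel's lemma. For $v\notin S_P$ choose $x_v$ so that $F(x_v)$ is a non-zero square, and for $v\in S_P$ choose any $x_v\in U(\Q_v)$.

The classes $a$ that are squares at all places of $S_P$ form a subgroup $A$ of finite index in $\Q^\times/\Q^{\times2}$. For $a\in A$ we have $\alpha_a\in\fB$, with $m=2$. By Theorem~\ref{t:brauer}, we may take
\[
\cH=\{a\in A:\alpha_a\in\fB_0\}.
\]
If $P$ is monic and irreducible of even degree, then $F(1,0)=1$. In this case $S_P$ is empty, $r=1$ and $R=11d$.

The indicator function of $\cH$ is the average of the characters $\chi$ of $(\Q^\times/\Q^{\times2})/\cH$. On the positive integers, each $\chi$ is completely multiplicative with values $\pm1$. Wirsing's theorem \cite{Wi} gives the mean value of any multiplicative function with values in $[-1,1]$ as its Euler product. For $\mu^2\chi$ this is
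\[
\prod_p\Big(1-\frac1p\Big)\Big(1+\frac{\chi(p)}p\Big)\geq0.
\]
The trivial character gives the claimed lower bound for the density. This proves the theorem.

For the corollary, consider the subgroup generated by the first $11d+1$ primes. Whenever $P$ is monic and irreducible of degree $d$, this subgroup meets $\cH$ non-trivially. It has fewer than $2^{11d+1}$ non-trivial elements, and $100\%$ of monic polynomials are irreducible. One of these elements therefore has the required property. \qed

\section{Random conic bundles}

\subsection{An inequality for Hilbert symbols}
The next lemma imposes no arithmetic condition on the integers that occur.

\begin{lemma}\label{l:box}
Let $a,a',b,b'$ be independent random variables, each taking finitely many non-zero integer values. Assume that $a'$ has the law of $a$ and that $b'$ has the law of $b$. Then
\[
\Prob\big[aa'X^2+bb'Y^2=Z^2\text{ has a rational point}\big]\geq\tfrac14\big(\E\,2^{-\omega(a)}\big)^2\big(\E\,2^{-\omega(b)}\big)^2.
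\]
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of $2$, $\infty$ and the primes dividing a value of $a$ or $b$. For $T\subset\Sigma$ put $K_T(a,b)=\prod_{v\in T}(a,b)_v$. By the Hasse--Minkowski theorem, the indicator function of solubility is
\[
\prod_{v\in\Sigma}\frac{1+(aa',bb')_v}{2}=2^{-\#\Sigma}\sum_{T\subset\Sigma}K_T(aa',bb').
\]
The probability in question is thus the average over $T$ of $\beta_T=\E K_T(aa',bb')$. The Hilbert symbol is bimultiplicative, so
\[
\beta_T=\E_{b,b'}\big(\E_aK_T(a,b)K_T(a,b')\big)^2\geq0.
\]

Suppose that $T$ contains neither $2$ nor $\infty$, and let $I_T(m)$ be the indicator of the event that no prime of $T$ divides $m$. Discarding non-negative terms twice, we find
\begin{align*}
\beta_T&\geq\E_{b,b'}\,I_T(b)I_T(b')\big(\E_aK_T(a,b)K_T(a,b')\big)^2\\
&=\E_{a,a'}\big(\E_b\,I_T(b)K_T(a,b)K_T(a',b)\big)^2\\
&\geq\E_{a,a'}\,I_T(a)I_T(a')\big(\E_b\,I_T(b)K_T(a,b)K_T(a',b)\big)^2=\E\,I_T(aa'bb').
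\end{align*}
The last step holds because the Hilbert symbol of two units at an odd prime is $1$. These sets $T$ make up a quarter of all subsets of $\Sigma$. The average of $I_T(aa'bb')$ over them is at least $2^{-\omega(aa'bb')}$. Since $\omega(aa'bb')\leq\omega(a)+\omega(a')+\omega(b)+\omega(b')$, independence completes the proof.
\end{proof}

\subsection{Many almost-prime values at one point}
We call a finite collection of polynomials in $\Z[t]$ \emph{admissible} if they are non-constant, irreducible over $\Q$ and pairwise non-proportional, and no prime divides all values of their product on $\Z$. The essential point in the following result is that $R$ does not depend on $m$.

\begin{proposition}\label{p:select}
For all $h,d\geq1$ there is $R=R(h,d)$ with the following property. For every $m\geq1$ there is $N=N(h,d,m)$ such that, if $L=hN$ and $P_1,\ldots,P_L$ is an admissible collection of degrees at most $d$, divided into $h$ blocks of size $N$, then there are
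\[
\gg B^2(\log B)^{-L-1}
\]
coprime pairs $1\leq u,v\leq B$ at which every block contains at least $m$ indices $k$ for which $v^{\deg P_k}P_k(u/v)$ is non-zero and has at most $R$ distinct prime factors.
\end{proposition}

\begin{proof}
Put $\varepsilon=1/(1000h)$ and choose an integer $\sigma\geq1$ with $1.01^{10}\exp(-\sigma)\leq\varepsilon$. Let
\[
\eta=\frac1{58+4\sigma},\qquad R=1+\frac d\eta.
\]
These numbers depend only on $h$ and $d$. Choose $N$ so large that
\[
\mu:=\frac{\log L}h\geq\max\{2m,100h\}.
\]

Write $g_k=g_{P_k}$. Let $M\geq2$ be square-free and divisible by every prime that divides the resultant of two of the polynomials. We also require that every prime up to $p_0(P)$ divides $M$, for each non-empty product $P$ of distinct $P_k$. By admissibility there is an integer $c$ such that $\prod_kP_k(c)$ is coprime to $M$.

Fix a prime $v\in(B/2,B]$ with $v\equiv1\bmod M$. All estimates below are uniform in $v$. Let $u$ run over the integers in $[1,B/2]$ with $u\equiv c\bmod M$, and put $\cX=B/(2M)$. The integers $F_k(u)=v^{\deg P_k}P_k(u/v)$ are coprime to $M$, and so are non-zero. For a prime $p<v$ with $p\nmid M$, the conditions $p\mid F_k(u)$ define disjoint sets of classes modulo $p$, with densities $g_k(p)$. Put
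\[
y=B^\eta,\qquad z=B^{\eta/L},\qquad \rho=\frac{\log L}{L},\qquad
V=\prod_{p<z,\ p\nmid M}\Big(1-\sum_{k=1}^Lg_k(p)\Big).
\]
Lemma~\ref{l:mertens} gives $V\asymp(\log B)^{-L}$ and
\begin{equation}\label{window}
\sum_{z\leq p<y}g_k(p)=\log L+o(1).
\end{equation}

For $J\subset\{1,\ldots,L\}$, let $\cS_J$ be the set of $u$ such that no prime below $z$ divides any $F_k(u)$, and such that for each $k\in J$ exactly one prime of $[z,y)$ divides $F_k(u)$. We claim that
\begin{equation}\label{claim}
(1-7\varepsilon)\rho^{\#J}\cX V\leq\#\cS_J\leq(1+7\varepsilon)\rho^{\#J}\cX V\qquad(\#J\leq2).
\end{equation}

To prove this, fix distinct primes $p_k\in[z,y)$ for $k\in J$, and consider the $u$ with $p_k\mid F_k(u)$ for $k\in J$. Let $I_1$ be the indicator that no prime below $z$ divides $\prod_{k\leq L}F_k(u)$. Let $I_2$ be the indicator that no prime of $[z,y)$ other than the $p_k$ divides $\prod_{k\in J}F_k(u)$. Lemma~\ref{l:beta} provides bounds $I_i^-\leq I_i\leq I_i^+$. For $I_1$ we take $\kappa=L$ and $s=9L+\sigma$. For $I_2$ we take $\kappa=2$ and $s=18+\sigma$, with sifting limit $y$. In both cases $|\theta^\pm|\leq\varepsilon$. From $(I_1^+-I_1)(I_2^+-I_2)\geq0$ we obtain the inequalities of the vector sieve \cite{BF},
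\[
I_1^-I_2^++I_1^+I_2^--I_1^+I_2^+\leq I_1I_2\leq I_1^+I_2^+.
\]
The two sieves and the $p_k$ involve disjoint sets of primes, so the main terms factorise. Since $2(1-\varepsilon)^2-(1+\varepsilon)^2\geq1-6\varepsilon$, both main terms lie between $1-6\varepsilon$ and $1+6\varepsilon$ times
\[
\cX V\prod_{k\in J}g_k(p_k)\prod_{\substack{z\leq p<y\\ p\notin\{p_k\}}}\Big(1-\sum_{k\in J}g_k(p)\Big).
\]
By \eqref{window}, the last product is $(1+o(1))L^{-\#J}$, and the sum of $\prod_{k\in J} g_k(p_k)$ over the choices of the $p_k$ is $(1+o(1))(\log L)^{\#J}$.

It remains to bound the error terms. Every modulus $e$ that occurs is at most
\[
y^2z^{9L+\sigma}y^{18+\sigma}\leq B^{\eta(29+2\sigma)}=B^{1/2},
\]
and there are $O(B^{1/2})$ terms in all. Each term involves at most $(dL)^{\omega(e)}\ll B^{1/4}$ residue classes, with an error $O(1)$ for each class. The total error is $O(B^{3/4})$, and \eqref{claim} follows.

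Fix a block, and for $u\in\cS_\emptyset$ let $\nu(u)$ be the number of $k$ in the block with $u\in\cS_{\{k\}}$. As $N\rho=\mu$, we deduce from \eqref{claim} that
\[
\sum_{u\in\cS_\emptyset}(\nu(u)-\mu)^2\leq\big((1+7\varepsilon)(2\mu^2+\mu)-2(1-7\varepsilon)\mu^2\big)\cX V\leq(28\varepsilon\mu^2+2\mu)\cX V.
\]
Hence $\nu(u)<\mu/2$ for at most $(112\varepsilon+8/\mu)\cX V\leq\cX V/(5h)$ values of $u$. Summing over the blocks leaves at least $\cX V/2$ values of $u$ for which $\nu(u)\geq m$ in every block.

If $u\in\cS_{\{k\}}$, then $F_k(u)$ has one prime factor below $y$. It has at most $d/\eta$ others, because $F_k(u)\ll B^d$. Finally, $u<v$ and $v$ is prime, so $\gcd(u,v)=1$. Summing over the $\gg B/\log B$ choices of $v$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:random}}
Put $h=k+l$ and $d=\max_i d_i$.

\begin{proposition}\label{p:ramsey}
There is $N=N(h,d)$ with the following property. For every admissible collection $(P_{i,j})_{i\leq h,\,j\leq N}$ with $\deg P_{i,j}=d_i$, there are indices $j_i\neq j_i'$, $1\leq i\leq h$, such that \eqref{paired} is abundant for $P_i=P_{i,j_i}$ and $P_i'=P_{i,j_i'}$.
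\end{proposition}

\begin{proof}
Take $R$ from Proposition~\ref{p:select}, then an integer $m>h4^{hR+1}$, and then $N=N(h,d,m)$. Let $(u,v)$ be one of the pairs provided by that proposition, and put $F_{i,j}=v^{d_i}P_{i,j}(u/v)$. For each $i$, fix a set of $m$ indices $j$ for which $F_{i,j}$ is non-zero and $\omega(F_{i,j})\leq R$. Choose $j_i$ and $j_i'$ uniformly from this set, with all choices independent. Let
\[
a=\prod_{i\leq k}F_{i,j_i},\qquad b=\prod_{i>k}F_{i,j_i},
\]
and define $a'$ and $b'$ in the same way from the $j_i'$.

The conic $aa'X^2+bb'Y^2=Z^2$ is isomorphic to the fibre of \eqref{paired} at $u/v$, since the powers of $v$ that occur are even. By Lemma~\ref{l:box}, it is soluble with probability at least $4^{-hR-1}$. The probability that $j_i=j_i'$ for some $i$ is at most $h/m$, which is smaller. Hence some choice with $j_i\neq j_i'$ for all $i$ has a smooth soluble fibre at $u/v$.

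There are at most $N^{2h}$ choices of indices. One of them therefore has $\gg B^2(\log B)^{-hN-1}$ soluble fibres of height at most $B$, for a sequence of $B$ tending to infinity.
\end{proof}

Let $W$ be the product of the primes up to $dhN$. Let $\cP_i(H)$ be the set of primitive irreducible polynomials $P\in\Z[t]$ of degree $d_i$ and height at most $H$, with $\gcd(P(0),W)=1$. As $H\to\infty$, this set contains a positive proportion of the polynomials of degree $d_i$ and height at most $H$.

Choose $P_{i,j}\in\cP_i(H)$ uniformly and independently for $i\leq h$ and $j\leq N$. With probability $1-o(1)$ no two are proportional, and then the collection is admissible. Indeed, a prime dividing $W$ does not divide the value of the product at $0$. Modulo any other prime $p$, the product is a non-zero polynomial of degree less than $p$.

For fixed indices $j_i\neq j_i'$, the tuple $(P_{i,j_i},P_{i,j_i'})_i$ is uniformly distributed on $\prod_i\cP_i(H)^2$. Proposition~\ref{p:ramsey} and the union bound show that the proportion of tuples in this set for which \eqref{paired} is abundant is at least $(1-o(1))N^{-2h}$. \qed

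\section{The order of magnitude}

\subsection{Preliminary reductions}
In Theorem~\ref{t:free}, the residue along $x_0=0$ is the class of $-FG$. Along a factor of $F$ it is the class of $-x_0G$, and along a factor of $G$ it is that of $-x_0F$. In Theorem~\ref{t:double}, the residue along a factor of $F(x)F(x')$ is the class of $G(y)G(y')$, and symmetrically. Each of these forms vanishes to order one along some divisor of the component in question, so each residue is non-trivial. This gives the stated values of $\Delta=\Delta(f)$. The upper bounds are then \eqref{serre}.

For the lower bounds it suffices to count integer vectors. Let $N^*(B)$ be the number of non-zero vectors in $\Z^{n+1}\cap[-B,B]^{n+1}$ whose fibre is smooth and soluble. Then $N^*(B)=2\sum_{j\geq1}N(f,B/j)$. By \eqref{serre}, the terms with $j>j_0$ contribute
\[
\ll j_0^{-1}B^{n+1}(\log B)^{-\Delta}+B^{n+1/2}.
\]
Taking $j_0$ to be a large constant, we see that it is enough to prove
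\begin{equation}\label{goal}
N^*(B)\gg B^{n+1}(\log B)^{-\Delta}.
\end{equation}

We need a lower bound of a classical type, see \cite{Wo}, with some uniformity in congruence conditions.

\begin{lemma}\label{l:weight}
In the setting of Lemma~\ref{l:rough}, assume that $F$ has no zero in $\cB$ or in any $\Lambda_p$, and that $g(p)\ll p^{-2}$. Let $\omega'(x)$ be the number of primes $p\nmid M$ that divide $F(x)$. Then, uniformly in $\ell$,
\[
\sum_{x\in\cA'}2^{-\omega'(x)}\gg h(\ell)B^k(\log B)^{-r/2}.
\]
\end{lemma}

\begin{proof}
Let $T$ be a uniformly random subset of $\cP$. By \eqref{fewprimes}, for $x\in\cA'$ we have
\[
2^{-\omega'(x)}\geq2^{-R}\Prob[\text{no prime of $T$ divides $F(x)$}].
\]
Apply Lemma~\ref{l:rough} with $\Omega_p$ enlarged to the whole zero set of $F$ for $p\in T$, and average over $T$. The sum is at least
\[
2^{-R-1}h(\ell)\cX\prod_{p\in\cP}\Big(1-\frac{g(p)+g_F(p)}2\Big),
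\]
and Lemma~\ref{l:mertens} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:double}}
Choose $x,x'$ uniformly among the vectors of $\Z^k\cap[-B,B]^k$ at which $F$ does not vanish, and choose $y,y'$ likewise for $G$, all independently. Lemma~\ref{l:weight}, with $\ell=1$ and all $\Omega_p$ empty, gives
\[
\E\,2^{-\omega(F(x))}\gg(\log B)^{-r_F/2},\qquad\E\,2^{-\omega(G(y))}\gg(\log B)^{-r_G/2}.
\]
By Lemma~\ref{l:box}, the fibre is soluble with probability $\gg(\log B)^{-r_F-r_G}$. This is \eqref{goal}. \qed

\subsection{Proof of Theorem~\ref{t:free}}
Write $x=(x_1,\ldots,x_n)$, $D=FG$ and $d=\deg D$. We use the notation of Lemmas~\ref{l:rough} and~\ref{l:weight} for the form $D$.

\smallskip
\noindent\emph{Step 1: a criterion for solubility.}
Fix $\xi\in\Z^n$ with $D(\xi)\neq0$ and put $a=-F(\xi)$. The conic above $(a:\xi)$ contains the point $(1:1:0)$. Let $M$ be divisible by $8D(\xi)^2$ and by all primes up to $p_0(D)$. Take $c=\xi$, and let $\cB$ be a box around a small positive multiple of $\xi$ on which $F$ and $G$ do not vanish. For $x\in\cA$, the ratios $F(x)/F(\xi)$ and $G(x)/G(\xi)$ are squares in $\mathbb R$ and in $\Q_p$ for all $p\mid M$.

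Let $\ell\leq B^{\delta/2}$ be square-free and coprime to $M$. Let $y$ be the largest power of $2$ with $2|a|\ell y\leq B$, so that $y\asymp B/\ell$. Take $x\in\cA$ and $x_0=a\ell q$, where $q\in(y,2y]$ is prime. Note that $x_0$ determines $\ell$ and $q$. Suppose that
\begin{enumerate}
\item[(i)] no prime $p\nmid M$ divides both $F(x)$ and $G(x)$;
\item[(ii)] $-D(x)$ is a non-zero square modulo every prime dividing $\ell$;
\item[(iii)] $\ell q\equiv1\bmod M$, and for each prime $p\nmid M$ the integer $-x_0G(x)$ is a non-zero square modulo $p$ if $p\mid F(x)$, while $-x_0F(x)$ is a non-zero square modulo $p$ if $p\mid G(x)$.
\end{enumerate}
At $\infty$ and at the primes dividing $M$, the conic above $(x_0:x)$ is isomorphic to the one above $(a:\xi)$. At every other prime $p\neq q$, its reduction has a smooth point. It is therefore soluble at all places except possibly $q$. Hilbert reciprocity gives solubility at $q$, so the conic has a rational point.

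Suppose that $x$ and $\ell$ satisfy (i) and (ii). Then (iii) prescribes the class of $q$ modulo $M$ and the value of $(\frac qp)$ for each of the $\omega'(x)$ primes $p\nmid M$ dividing $D(x)$. The number of such $q$ is
\begin{equation}\label{qcount}
2^{-\omega'(x)}\sum_m\pm\sum_{\substack{y<q\leq2y\\ \ell q\equiv1\bmod M}}\Big(\frac qm\Big)+O(1).
\end{equation}
Here $m$ runs over the square-free divisors of $D(x)$ coprime to $M$, the sign for $m=1$ is positive, and the error accounts for the primes $q\mid D(x)$.

\smallskip
\noindent\emph{Step 2: exceptional moduli.}
Put $A=r+4$. Call a square-free integer $m\in(1,B^{d+1}]$ coprime to $M$ \emph{exceptional} if
\[
\bigg|\sum_{\substack{y<q\leq2y\\ q\equiv b\bmod M}}\Big(\frac qm\Big)\bigg|>\frac y{(\log B)^A}
\]
for some power of two $y\in[B^{1/2},B]$ and some class $b$ coprime to $M$.

Fix $y$ and $b$, and raise the sum to the power $j=4(d+1)$. The result has the form $\sum_{i\leq(2y)^j}c_i(\frac im)$, where $0\leq c_i\leq j!$ and $c_i$ does not depend on $m$. The large sieve \cite[Theorem 7.13]{IK} states that
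\[
\sum_{m\leq Q}\ \sum_{\substack{\chi\bmod m\\ \text{primitive}}}\Big|\sum_{i\leq I}c_i\chi(i)\Big|^2\leq(Q^2+I)\sum_{i\leq I}|c_i|^2.
\]
With $Q=B^{d+1}$ and $I=(2y)^j$, the right side is $O(y^{2j})$. Summing over $y$ and $b$, we find that there are $O((\log B)^{A_1})$ exceptional moduli, where $A_1=2jA+1$. By the Siegel--Walfisz theorem, they all exceed $(\log B)^{A_2}$ for large $B$, where $A_2=2(A_1+r+2)$.

Let $m$ be exceptional. If it has a prime factor $p>B^{1/2}$, then $p\mid D(x)$ for $O(B^n/p+B^{n-1})$ vectors $x\in\cA$. Otherwise $m$ has a divisor $e$ with $\min\{m,B^{1/2}\}\leq e\leq B$. By \eqref{level}, we then have $e\mid D(x)$ for $O(B^nd^{\omega(e)}/e)=O(B^ne^{-1/2})$ vectors. In both cases the number of $x$ with $m\mid D(x)$ is $O(B^n(\log B)^{-A_2/2})$. Hence $D(x)$ has an exceptional divisor for only $O(B^n(\log B)^{-r-2})$ vectors $x\in\cA$.

\smallskip
\noindent\emph{Step 3: the count.}
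Call $x\in\cA$ \emph{bad} if $D(x)$ has an exceptional divisor, or if $2^{\omega'(x)}>(\log B)^{r+2}$, or if some prime $p\geq z$ divides both $F(x)$ and $G(x)$. Since $F$ and $G$ are coprime, Ekedahl's sieve \cite[Theorem 3.3]{Bh} shows that the last condition holds for $O(B^n/z+B^{n-1})$ vectors. Together with Step 2, this gives
\begin{equation}\label{bad}
\sum_{x\text{ bad}}2^{-\omega'(x)}\ll B^n(\log B)^{-r-2}.
\end{equation}
If $x$ is not bad, then the terms $m>1$ in the sum over $m$ in \eqref{qcount} total at most $y/(\log B)^2$. By the prime number theorem in progressions, \eqref{qcount} is then
\[
\gg2^{-\omega'(x)}\frac B{\ell\log B}.
\]

For $p\mid\ell$, let $\Lambda_p$ be the set on which $-D$ is a non-zero square. For $p\in\cP$, let $\Omega_p$ be the set $F=G=0$. The Lang--Weil estimate gives $h(p)=\frac12+O(p^{-1/2})$ and $g(p)\ll p^{-2}$. Every $x\in\cA'$ that is not bad satisfies (i) and (ii). Lemma~\ref{l:weight} and \eqref{bad} now yield
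\[
N^*(B)\gg\frac{B^{n+1}}{\log B}\sum_{\substack{\ell\leq B^{\delta/2}\\ \gcd(\ell,M)=1}}\frac{\mu(\ell)^2}\ell\Big(\frac{h(\ell)}{(\log B)^{r/2}}-O\big((\log B)^{-r-2}\big)\Big).
\]
The standard estimate for multiplicative functions \cite[Theorem 1.1]{IK} shows that the sum of $\mu(\ell)^2h(\ell)/\ell$ over this range is $\gg(\log B)^{1/2}$. The sum of $1/\ell$ is $O(\log B)$. Therefore $N^*(B)\gg B^{n+1}(\log B)^{-(r+1)/2}$, which is \eqref{goal}. \qed

\end{document}
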